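\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\textsf{E}}
\newcommand{\PP}{\textsf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert #1\Bigr\rVert}

\title{Failure of the Square-Root Law for Unconditional Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $K\ge1$, and let $u_K(n)$ be the largest integer $k$ such that every
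$n$-dimensional normed space has a $k$-dimensional subspace with a
$K$-unconditional basis. Figiel and Johnson showed in 1980 that
$u_K(n)\le CK\sqrt n$. We prove that $\sqrt n$ is not the true order for any
$K$:
\[
u_K(n)\le n^{1/3+o(1)}.
\]
The same construction gives $n$-dimensional spaces in which every subspace of
dimension at least $n^{2/5+\eta}$ has unconditional basis constant at least
$c_\eta\log n/\log\log n$. Both statements remain true when unconditionality is
weakened to random unconditional divergence.
\end{abstract}

\section{Introduction and statement of the main results}

Let $X$ be a real normed space and let $K\ge1$. Nonzero vectors
$x_1,\dots,x_k\in X$ form a \emph{$K$-unconditional sequence} if
\[
\Norm{\sum_{i=1}^k\theta_i\alpha_ix_i}\le K\Norm{\sum_{i=1}^k\alpha_ix_i}
\qquad\text{for all }\alpha_i\in\R,\ \theta_i\in\{-1,1\}.
\]
Denote by $u_K(n)$ the largest $k$ such that every $n$-dimensional normed space
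contains a $K$-unconditional sequence of length $k$. Finding the order of growth
of $u_K(n)$ is the finite-dimensional form of the unconditional basic sequence
problem.

For $K>1$, Milman's version of Dvoretzky's theorem \cite{Milman} gives
$u_K(n)\ge c_K\log n$. Alon and Milman \cite{AlonMilman} raised this to
$\exp(c_K\sqrt{\log n})$ by finding a large subspace close to either $\ell_2^k$
or $\ell_\infty^k$. Under additional geometric assumptions there are
unconditional, and even symmetric, sequences of polynomial length; see Figiel,
Lindenstrauss and Milman \cite{FLM}, Amir and Milman \cite{AmirMilman}, and
Gowers \cite{Gowers}. The dependence on $K$ as $K\to1$ was studied by Klartag
and Novikov \cite{KlartagNovikov}.

In the opposite direction, Figiel and Johnson \cite{FJ} found $n$-dimensional
spaces in which every $k$-dimensional subspace has Gordon--Lewis constant, and
hence unconditional basis constant, at least $ck/\sqrt n$. Therefore
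\begin{equation}\label{eq:FJ}
u_K(n)\le CK\sqrt n .
\end{equation}
To our knowledge, \eqref{eq:FJ} has remained the best upper bound. Their
examples are large subspaces of $\ell_\infty^N$, and in that class the exponent
$1/2$ cannot be lowered. Indeed, Schechtman and Tomczak-Jaegermann \cite{STJ}
proved that an $n$-dimensional subspace of $\ell_\infty^N$ contains a
$2$-isomorphic copy of $\ell_\infty^m$ with $m$ of order
$\sqrt n/(\log N\log\log N)$.

Throughout, $C,c>0$ are absolute constants unless subscripts or the context
indicate a dependence, $\log$ is the natural logarithm, and
$[N]=\{1,\dots,N\}$. The coordinates of $x\in\R^N$ are written $x(a)$, and
$x^*(1)\ge\dots\ge x^*(N)$ is the non-increasing rearrangement of their absolute
values. The $\ell_p$-norms carry a subscript, and $\eps_1,\eps_2,\dots$ are
independent symmetric signs.

The infinite-dimensional problem was solved by Gowers and Maurey \cite{GM}, who
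built a Banach space with no infinite unconditional basic sequence. They
developed a coding method of Maurey and Rosenthal \cite{MR}, which we recall.
One norms the space by sums $f_1+\dots+f_\ell$ of averaging functionals, where
the size of $f_{j+1}$ is an injective function of $(f_1,\dots,f_j)$. Such a sum
is large on a suitably chosen vector. After a change of signs, the coding
prevents every sum of this kind from being large. The sizes grow very rapidly,
so this coding is not suited to subspaces whose dimension is a power of $n$.

We are thus led to the question whether \eqref{eq:FJ} has the right order. Are
there constants $K$ and $c>0$ such that every $n$-dimensional normed space
contains a $K$-unconditional sequence of length $c\sqrt n$, or at least of
length $n^{1/2-o(1)}$? Our main result answers both questions in the negative.

\begin{theorem}\label{thm:main}
Fix $K\ge1$ and $\eta>0$. For all sufficiently large $n$,
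\[
u_K(n)<n^{1/3+\eta}.
\]
\end{theorem}

The proof rules out a weaker property than unconditionality, studied by
L\'opez-Abad and Tradacete \cite{LAT}.

\begin{definition}\label{def:RUD}
Nonzero vectors $x_1,\dots,x_k$ form a \emph{$K$-RUD sequence} (a sequence of
random unconditional divergence) if
\[
\Norm{\sum_{i=1}^k\alpha_ix_i}\le K\,\E\Norm{\sum_{i=1}^k\eps_i\alpha_ix_i}
\qquad\text{for all }\alpha_i\in\R .
\]
\end{definition}

Every $K$-unconditional sequence is $K$-RUD. The $K$-RUD property is preserved
when we discard some vectors or multiply the vectors by nonzero scalars.
Theorem~\ref{thm:main} will be deduced from the following quantitative result.

\begin{theorem}\label{thm:quant}
Fix an integer $J\ge1$ and a number $\kappa$ with
\[
\frac{J+1}{3J+2}<\kappa<\frac12 .
\]
There is $c=c(J,\kappa)>0$ such that for all sufficiently large $n$ some
$n$-dimensional normed space $X$ has the following property. If $X$ contains a
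$K$-RUD sequence of length at least $n^\kappa$, then
\begin{equation}\label{eq:quant}
K\ge c\Bigl(\frac{\log n}{\log\log n}\Bigr)^{1/J}.
\end{equation}
\end{theorem}

\begin{remark}
The thresholds $(J+1)/(3J+2)$ are $2/5,\,3/8,\,4/11,\dots$, and they decrease to
$1/3$. We do not determine the exact order of $u_K(n)$; in particular, we do not
claim that the exponent $1/3$ is optimal. Unlike the theorem of \cite{FJ}, our
result gives no estimate for the Gordon--Lewis constant.
\end{remark}

Let us describe the space and the plan of the proof. As in \cite{FJ}, we work
in an $n$-dimensional subspace $W\subset\R^{2n}$ on which the $\ell_1$- and
$\ell_2$-norms are equivalent. We enlarge the supremum norm on $W$ by adding
functionals of Maurey--Rosenthal type,
\[
x\longmapsto\sum_{j=1}^{\ell}\frac1{|A_j|}\sum_{a\in A_j}x(a).
\]
The coding is different, however. The sizes $|A_j|$ are fixed in advance and
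grow only by a polylogarithmic factor at each step. The sets
$A_1,\dots,A_{j-1}$ determine a random coloring of the coordinates, and $A_j$ is
required to be monochromatic for that coloring.

The argument then has two halves. First, a RUD sequence of length $k$ in $W$
consists mostly of vectors with roughly $n/k^2$ significant coordinates at most.
Together these vectors provide enough coordinates for the pigeonhole principle
to produce $A_1,A_2,\dots$ one after another. This gives a small subfamily whose
sum has large norm. Second, the significant coordinates of this subfamily form a
much smaller set $U$, on which a typical coloring has no large monochromatic
subset. This makes the sum with random signs have bounded expected norm. The
sizes $|A_j|$ must lie between $n/k^2$ and $k$, which accounts for the exponent
$1/3$.

The difficulty in the second half is that the subspace, and with it the set $U$,
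is chosen after the colorings. Some colorings may then be far from typical on
$U$. We show that, simultaneously for all small sets $U$, fewer than $2n$
colorings are exceptional. Random signs make all the corresponding functionals
small at once.

Section 2 states two standard estimates and fixes the parameters. Section 3
treats the random colorings, first for one set $U$ and then uniformly. Section 4
extracts a sparse subfamily from an arbitrary RUD sequence. Section 5 estimates
the aligned and random sums of this subfamily, and Section 6 proves
Theorems~\ref{thm:quant} and~\ref{thm:main}.

\section{Standard estimates and choice of parameters}

The one non-elementary result that the proof uses is Kashin's theorem
\cite{Kashin}.

\begin{theorem}[Kashin]\label{thm:kashin}
There is an absolute constant $C_0$ such that for every $n\ge1$ some
$n$-dimensional subspace $W\subset\R^{2n}$ satisfies
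\begin{equation}\label{eq:kashin}
\sqrt n\,\norm{x}_2\le C_0\norm{x}_1,\qquad x\in W .
\end{equation}
\end{theorem}

We also need the usual maximal inequality for Rademacher sums.

\begin{lemma}\label{lem:max}
If $v_1,\dots,v_m\in\R^k$ satisfy $\norm{v_h}_2\le\sigma$ for all $h$, then
\[
\E\max_{h\le m}\Bigl|\sum_{i=1}^k\eps_iv_h(i)\Bigr|\le\sigma\sqrt{2\log(2m)} .
\]
\end{lemma}

\begin{proof}
Let $Z$ denote the maximum. By Jensen's inequality and $\cosh s\le e^{s^2/2}$,
\[
e^{\lambda\E Z}\le\E e^{\lambda Z}\le2m\,e^{\lambda^2\sigma^2/2},
\qquad\lambda>0 .
\]
Take logarithms and optimize in $\lambda$.
\end{proof}

\begin{notation}\label{not:par}
Fix $J$ and $\kappa$ as in Theorem~\ref{thm:quant}, and put $\mu:=1-2\kappa>0$.
The lower bound on $\kappa$ is equivalent to $\mu+\mu/J<\kappa$. Choose
$\delta>0$ with
\begin{equation}\label{eq:delta}
\mu+\frac\mu J+10\delta<\kappa,
\end{equation}
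and put $M:=\lceil4/\delta\rceil$. From now on $n$ is assumed to be sufficiently
large in terms of $J,\kappa,\delta$ only. Set
\begin{gather*}
N:=2n,\qquad k:=\lceil n^\kappa\rceil,\qquad t:=n^{\kappa-2\delta},\qquad
R:=\bigl\lceil n^{(\mu+2\delta)/J}\bigr\rceil,\\
\Lambda:=\Bigl\lfloor\Bigl(\frac{\delta\log n}{4\log\log n}\Bigr)^{1/J}\Bigr\rfloor,
\qquad L:=\Lambda^J,\qquad G:=\lceil\log^3n\rceil,\\
s_j:=\bigl\lceil n^{\mu+2\delta}\bigr\rceil G^{\,j-1}\quad(1\le j\le L),
\qquad S:=s_1+\dots+s_L,\\
q_{r,j}:=\Bigl\lfloor\frac{tR^{r-1}}{s_j}\Bigr\rfloor
\qquad(1\le r\le J,\ 1\le j\le L).
\end{gather*}
\end{notation}

Note that $\Lambda\to\infty$ as $n\to\infty$, while $L\le\log n/\log\log n$.

\begin{lemma}\label{lem:par}
We have $R^J\le N$ and
\begin{equation}\label{eq:par}
SR\le t\,n^{-2\delta},\qquad
\frac{tR^{r-1}}{2s_j}\le q_{r,j}\le N,\qquad
N^{s_1+\dots+s_{j-1}}\le e^{s_j/(2L)}
\end{equation}
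for all $r\le J$ and $j\le L$.
\end{lemma}

\begin{proof}
Since $4\le G\le\log^4n$, we have $G^L\le n^\delta$, and hence
\[
S\le2s_L\le4n^{\mu+2\delta}G^{L-1}\le n^{\mu+3\delta}.
\]
Also $R\le n^{\mu/J+3\delta}$. By \eqref{eq:delta},
$SR\le n^{\kappa-4\delta}=tn^{-2\delta}$. In particular $s_j\le t$, which gives
the lower bound for $q_{r,j}$. Both $R^J$ and $q_{r,j}$ are at most
\[
tR^J\le2^Jn^{\kappa+\mu}=2^Jn^{1-\kappa}\le N .
\]
Finally, $s_1+\dots+s_{j-1}\le2s_j/G$ and $G\ge4L\log N$, which gives the last
inequality in \eqref{eq:par}.
\end{proof}

\section{Uniform control of exceptional colorings}

In this section we define the coding and choose it at random. The goal is a
single choice that works for all small sets of coordinates.

\begin{definition}\label{def:stem}
Let $1\le r\le J$ and $0\le\ell\le\Lambda^r$. A \emph{stem} of type $r$ and
length $\ell$ is a tuple
\[
\pi=(r;A_1,\dots,A_\ell),\qquad A_j\subset[N],\quad|A_j|=s_j .
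\]
The sets $A_j$ may overlap. For $0\le j\le\ell$ write
$\pi|_j:=(r;A_1,\dots,A_j)$. The functional of $\pi$ is
\[
f_\pi(x):=\sum_{j=1}^\ell\frac1{s_j}\sum_{a\in A_j}x(a),\qquad x\in\R^N,
\]
with $f_\pi=0$ when $\ell=0$.

A \emph{coding} assigns to each stem $\pi$ of type $r$ and length
$j-1<\Lambda^r$ a coloring
\[
\chi_\pi:[N]\to[q_{r,j}].
\]
Given $U\subset[N]$, such a stem is \emph{$U$-exceptional} if some color class
of $\chi_\pi$ contains more than $s_j/L$ points of $U$.
\end{definition}

A \emph{random coding} is one in which all the values $\chi_\pi(a)$ are
independent, and each is uniformly distributed on its set of colors. We first
consider a set $U$ that does not depend on the coding.

\begin{lemma}\label{lem:fixed}
Fix $r\le J$ and $U\subset[N]$ with $|U|\le SR^r$. For a random coding, the
expected number of $U$-exceptional stems of type $r$ is at most $1$.
\end{lemma}

\begin{proof}
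Consider a stem $\pi$ of type $r$ and length $j-1<\Lambda^r$. Put $q:=q_{r,j}$
and $h:=\lfloor s_j/L\rfloor+1$. A union bound over the colors and the
$h$-element subsets of $U$ gives
\[
\PP\{\pi\text{ is $U$-exceptional}\}
\le q\binom{|U|}{h}q^{-h}
\le N\Bigl(\frac{e|U|}{qh}\Bigr)^h .
\]
By Lemma~\ref{lem:par},
\[
\frac{e|U|}{qh}
\le e\,SR^r\cdot\frac{2s_j}{tR^{r-1}}\cdot\frac L{s_j}
=\frac{2eLSR}{t}\le2eLn^{-2\delta}\le\frac1e .
\]
So the probability is at most $Ne^{-s_j/L}$. There are at most
$N^{s_1+\dots+s_{j-1}}\le e^{s_j/(2L)}$ stems of type $r$ and length $j-1$. The
expected number of exceptional stems is therefore at most
\[
\sum_{j=1}^{\Lambda^r}Ne^{-s_j/(2L)}\le LNe^{-s_1/(2L)}\le1 .\qedhere
\]
\end{proof}

A set $U$ chosen after the coding can have exceptional stems: it may itself be a
large subset of a color class. The next proposition limits their number.

\begin{proposition}\label{prop:coding}
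There is a coding with the following property. For every $r\le J$ and every
$U\subset[N]$ with $|U|\le SR^r$, fewer than $N$ stems of type $r$ are
$U$-exceptional.
\end{proposition}

\begin{proof}
Take a random coding, and fix $r$ and $U$. Whether $\pi$ is $U$-exceptional
depends only on $\chi_\pi$, so these events are independent. Let $p_\pi$ be
their probabilities. By Lemma~\ref{lem:fixed}, the probability that at least $N$
of them occur is at most
\[
\sum_{\{\pi_1,\dots,\pi_N\}}p_{\pi_1}\cdots p_{\pi_N}
\le\frac1{N!}\Bigl(\sum_\pi p_\pi\Bigr)^N\le\frac1{N!},
\]
where the first sum runs over sets of $N$ distinct stems of type $r$. There are
at most $J2^N$ pairs $(r,U)$, and $J2^N/N!<1$.
\end{proof}

\section{Sparse subfamilies of RUD sequences}

We next study RUD sequences in a subspace $W\subset\R^N$ satisfying
\eqref{eq:kashin}. The coding plays no role here. In this section
$\norm{\cdot}$ is any norm on $\R^N$ such that
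\begin{equation}\label{eq:sandwich}
\norm{x}_\infty\le\norm{x}\le L\norm{x}_\infty .
\end{equation}
The first lemma is the place where the length of the sequence and the geometry
of $W$ interact. Using \eqref{eq:kashin} in this way goes back to Figiel and
Johnson \cite{FJ}.

\begin{lemma}\label{lem:overlap}
Let $x_1,\dots,x_k\in W$ be a $K$-RUD sequence with $K\le L$ and
$\norm{x_i}_\infty\le1$ for all $i$. Then
\begin{equation}\label{eq:D}
D:=\max_{a\in[N]}\sum_{i=1}^k|x_i(a)|\le\log^5n,
\end{equation}
and $\norm{x_i}_2^2\le n^{\mu+\delta}$ for at least $k/2$ indices $i$.
\end{lemma}

\begin{proof}
Choose signs $\theta_i$ with $\norm{\sum_i\theta_ix_i}_\infty=D$. Since
$|x_i(a)|\le1$, we have $\sum_ix_i(a)^2\le D$ for every $a$. The RUD property,
\eqref{eq:sandwich} and Lemma~\ref{lem:max} give
\[
D\le\Norm{\sum_i\theta_ix_i}
\le K\,\E\Norm{\sum_i\eps_ix_i}
\le KL\,\E\Norm{\sum_i\eps_ix_i}_\infty
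\le L^2\sqrt{2D\log(2N)} .
\]
Thus $D\le2L^4\log(2N)\le\log^5n$. By \eqref{eq:kashin},
\[
\sum_{i=1}^k\norm{x_i}_2
\le\frac{C_0}{\sqrt n}\sum_{a=1}^N\sum_{i=1}^k|x_i(a)|
\le2C_0D\sqrt n .
\]
Hence at least $k/2$ indices satisfy
\[
\norm{x_i}_2\le\frac{4C_0D\sqrt n}{k}\le4C_0Dn^{\mu/2}\le n^{(\mu+\delta)/2}.
\qedhere
\]
\end{proof}

We now normalize the vectors according to the decay of their coordinates and
pass to a random subfamily. This makes them almost disjointly supported.

\begin{proposition}\label{prop:sparse}
Let $x_1,\dots,x_k\in W$ be a $K$-RUD sequence with $K\le L$. There exist
$Q\subset[k]$, nonzero scalar multiples $y_i$ of $x_i$ for $i\in Q$, an integer
$r_0\in[J]$ and a set $B\subset[N]$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $i\in Q$ we have $\norm{y_i}_\infty\le1$,
$\norm{y_i}_2^2\le n^{\mu+\delta}$, and
\[
\#\{a:|y_i(a)|>\Lambda^{-r}\}\le R^r,\qquad1\le r\le J .
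\]
\item For each $a\in[N]$ and each nonempty $I\subset Q$,
\[
\sum_{i\in I}|y_i(a)|\le M\max_{i\in I}|y_i(a)|+\frac1{2L}.
\]
\item We have $|B|\ge tR^{r_0-1}$, and for each $a\in B$ there is $i(a)\in Q$
such that
\[
y_{i(a)}(a)\ge\Lambda^{1-r_0},\qquad
\sum_{i\in Q\setminus\{i(a)\}}|y_i(a)|\le\frac1{2L}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Normalization.} Multiplying by positive scalars, we may assume that
\begin{equation}\label{eq:normalize}
\max_{1\le r\le J}\Lambda^{r-1}x_i^*(R^{r-1})=1,\qquad1\le i\le k .
\end{equation}
The term $r=1$ shows that $\norm{x_i}_\infty\le1$, so Lemma~\ref{lem:overlap}
applies. By the pigeonhole principle there are $r_0\in[J]$ and a set $Q_0$ of
$k_0\ge k/(2J)$ indices such that, for $i\in Q_0$, the maximum in
\eqref{eq:normalize} is attained at $r_0$ and
$\norm{x_i}_2^2\le n^{\mu+\delta}$.

Let $i\in Q_0$. For $1\le r\le J-1$, \eqref{eq:normalize} gives
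$x_i^*(R^r)\le\Lambda^{-r}$. The same holds for $r=J$, because
\[
x_i^*(R^J)\le\norm{x_i}_2R^{-J/2}\le n^{-\delta/2}\le\Lambda^{-J}.
\]
Thus $\pm x_i$ satisfy (a). At least $R^{r_0-1}$ coordinates of $x_i$ have
absolute value at least $\Lambda^{1-r_0}$, and at least half of these have a
common sign. We can therefore choose $y_i\in\{x_i,-x_i\}$ and $B_i\subset[N]$
with
\[
|B_i|=b:=\lceil R^{r_0-1}/2\rceil,\qquad y_i(a)\ge\Lambda^{1-r_0}\quad(a\in B_i).
\]

\emph{Random selection.} Put $\rho:=n^{-\delta}$ and $\tau:=n^{-\delta/4}$. Let
$Q$ contain each element of $Q_0$ independently with probability $\rho$. For
$a\in[N]$ define
\[
H(a):=\{i\in Q_0:|y_i(a)|>\tau\}.
\]
By \eqref{eq:D},
\begin{equation}\label{eq:H}
\rho\,|H(a)|\le\frac{\rho D}{\tau}\le n^{-\delta/2}.
\end{equation}
Since $\Lambda^{1-r_0}\ge1/L>\tau$, we have $i\in H(a)$ whenever $a\in B_i$. We
claim that each of the following four events has probability tending to one.
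\begin{enumerate}[label=(\roman*)]
\item $|H(a)\cap Q|\le M$ for all $a\in[N]$.
\item $\sum_{i\in Q\setminus H(a)}|y_i(a)|\le1/(2L)$ for all $a\in[N]$.
\item $|Q|\ge\rho k_0/2$.
\item At most $\rho k_0b/4$ pairs $(i,a)$ satisfy $i\in Q$, $a\in B_i$ and
$H(a)\cap Q\ne\{i\}$.
\end{enumerate}

For (i), \eqref{eq:H} gives
\[
\PP\{|H(a)\cap Q|\ge M\}\le(\rho|H(a)|)^M\le n^{-\delta M/2}\le n^{-2},
\]
and we sum over the $2n$ values of $a$.

For (ii), the variable $Z_a:=\tau^{-1}\sum_{i\in Q\setminus H(a)}|y_i(a)|$ is a
sum of independent $[0,1]$-valued variables, and $\E Z_a\le\rho D/\tau\le1$.
Since $e^s\le1+2s$ on $[0,1]$, we get $\E e^{Z_a}\le e^2$. Hence
$\PP\{Z_a>2\log n\}\le e^2n^{-2}$. We sum over $a$ and note that
$2\tau\log n\le1/(2L)$.

For (iii), Chebyshev's inequality bounds the probability of failure by
$4/(\rho k_0)$, which tends to zero because $\kappa>\delta$.

For (iv), fix $i\in Q_0$ and $a\in B_i$. The pair $(i,a)$ is counted only if $Q$
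contains both $i$ and some other element of $H(a)$. By \eqref{eq:H} this has
probability at most $\rho n^{-\delta/2}$. Markov's inequality then bounds the
probability of failure by $4n^{-\delta/2}$.

\emph{Conclusion.} Fix $Q$ satisfying (i)--(iv). Property (b) follows from (i)
and (ii). By (iii) and (iv), the number of pairs $(i,a)$ with $i\in Q$,
$a\in B_i$ and $H(a)\cap Q=\{i\}$ is at least
\[
\frac{\rho k_0b}{4}\ge\frac{n^{\kappa-\delta}R^{r_0-1}}{16J}\ge tR^{r_0-1}.
\]
In such a pair, $a$ determines $i$; call it $i(a)$. Let $B$ be the set of
coordinates $a$ that occur. Then (c) follows from the choice of the sets $B_i$
and from (ii).
\end{proof}

\section{Aligned sums and random sums}

Fix a coding with the property stated in Proposition~\ref{prop:coding}. It
defines a norm as follows.

\begin{definition}\label{def:norm}
A stem $\pi=(r;A_1,\dots,A_\ell)$ is \emph{special} if $\chi_{\pi|_{j-1}}$ is
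constant on $A_j$ for each $1\le j\le\ell$. For $x\in\R^N$ set
\begin{equation}\label{eq:norm}
\norm{x}:=\max\Bigl\{\norm{x}_\infty,\ \max_{\pi\text{ special}}|f_\pi(x)|\Bigr\}.
\end{equation}
\end{definition}

Each $f_\pi$ is a sum of at most $L$ averages, so this norm satisfies
\eqref{eq:sandwich}. Throughout this section, $(y_i)_{i\in Q}$, $r_0$ and $B$
have properties (a)--(c) of Proposition~\ref{prop:sparse}. We first find a small
subfamily with a large sum.

\begin{proposition}\label{prop:lower}
There is a nonempty set $I\subset Q$ with $|I|\le S$ and
\[
\Norm{\sum_{i\in I}y_i}\ge\frac\Lambda2 .
\]
\end{proposition}

\begin{proof}
We construct a special stem of type $r_0$ and length $\ell:=\Lambda^{r_0}$ whose
sets lie in $B$. Suppose that $A_1,\dots,A_{j-1}$ have been chosen, where
$j\le\ell$. The coloring assigned to $(r_0;A_1,\dots,A_{j-1})$ uses $q_{r_0,j}$
colors, and by (c),
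\[
|B|\ge tR^{r_0-1}\ge q_{r_0,j}\,s_j .
\]
Hence $B$ has a monochromatic subset $A_j$ of size $s_j$. Let $\pi$ be the
resulting special stem, and put
\[
I:=\{i(a):a\in A_1\cup\dots\cup A_\ell\},\qquad y:=\sum_{i\in I}y_i .
\]
Then $|I|\le S$. For $a\in A_1\cup\dots\cup A_\ell$, property (c) gives
\[
y(a)\ge\Lambda^{1-r_0}-\frac1{2L}\ge\frac12\Lambda^{1-r_0}.
\]
Therefore $\norm{y}\ge f_\pi(y)\ge\Lambda^{r_0}\cdot\frac12\Lambda^{1-r_0}=\Lambda/2$.
\end{proof}

The next estimate holds for every small subfamily. In particular, it does not
matter that the set found above depends on the coding.

\begin{proposition}\label{prop:upper}
For every nonempty $I\subset Q$ with $|I|\le S$,
\[
\E\Norm{\sum_{i\in I}\eps_iy_i}\le3M+4 .
\]
\end{proposition}

\begin{proof}
Put $z:=\sum_{i\in I}\eps_iy_i$ and $w(a):=\sum_{i\in I}|y_i(a)|$, so that
$|z(a)|\le w(a)$. For $1\le r\le J$ define
\[
U_r:=\Bigl\{a\in[N]:\max_{i\in I}|y_i(a)|>\Lambda^{-r}\Bigr\}.
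\]
By (a), $|U_r|\le SR^r$. By (a), (b) and $1/L\le\Lambda^{-r}$,
\begin{equation}\label{eq:w}
w(a)\le M+1\quad(a\in[N]),\qquad
w(a)\le(M+1)\Lambda^{-r}\quad(a\notin U_r).
\end{equation}

Let $\Pi$ be the union, over $r\le J$, of the sets of $U_r$-exceptional stems of
type $r$. This family does not depend on the signs $\eps_i$, and $|\Pi|\le JN$
by Proposition~\ref{prop:coding}. Define
\[
\Phi:=\max_{\pi\in\Pi}|f_\pi(z)|,
\]
with $\Phi=0$ if $\Pi$ is empty. We first show that $\E\Phi\le1$. For any stem
$\pi$ and any $i\in I$, the Cauchy--Schwarz inequality and (a) give
\[
|f_\pi(y_i)|\le\frac{L\norm{y_i}_2}{\sqrt{s_1}}\le Ln^{-\delta/2}.
\]
Moreover, $\sum_{i\in I}|f_\pi(y_i)|\le f_\pi(w)\le(M+1)L$ by \eqref{eq:w}.
Consequently,
\[
\sum_{i\in I}f_\pi(y_i)^2\le(M+1)L^2n^{-\delta/2},
\]
and Lemma~\ref{lem:max} yields
\begin{equation}\label{eq:Phi}
\E\Phi\le Ln^{-\delta/4}\sqrt{2(M+1)\log(2JN)}\le1 .
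\end{equation}

Now fix the signs, and let $\pi=(r;A_1,\dots,A_\ell)$ be any special stem. Let
$p$ be the largest $j\in\{1,\dots,\ell\}$ for which $\pi|_{j-1}$ is
$U_r$-exceptional, and let $p=0$ if there is no such $j$. We split the sum
defining $f_\pi(z)$ at the index $p$.

If $p\ge1$, the terms with $j<p$ add up to $f_{\pi|_{p-1}}(z)$. Since
$\pi|_{p-1}\in\Pi$, this has absolute value at most $\Phi$. The term with $j=p$
has absolute value at most $M+1$ by \eqref{eq:w}.

If $j>p$, then $A_j$ lies in one color class of $\chi_{\pi|_{j-1}}$, and the
stem $\pi|_{j-1}$ is not $U_r$-exceptional. Hence $|A_j\cap U_r|\le s_j/L$, and
\eqref{eq:w} gives
\[
\frac1{s_j}\sum_{a\in A_j}|z(a)|
\le\frac{M+1}{L}+(M+1)\Lambda^{-r}\le2(M+1)\Lambda^{-r}.
\]
There are at most $\Lambda^r$ such indices $j$, so together they contribute at
most $2(M+1)$.

We have shown that $|f_\pi(z)|\le\Phi+3(M+1)$ for every special stem. Since
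$\norm{z}_\infty\le M+1$, it follows that $\norm{z}\le\Phi+3(M+1)$. Taking
expectations and using \eqref{eq:Phi} finishes the proof.
\end{proof}

\section{Construction of the space and proof of the main theorem}

It remains to assemble the results of Sections 3--5.

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Choose the parameters as in Notation~\ref{not:par}, a subspace $W\subset\R^N$ as
in Theorem~\ref{thm:kashin}, and a coding as in Proposition~\ref{prop:coding}.
Let $X$ be $W$ equipped with the norm \eqref{eq:norm}. Then $\dim X=n$.

Suppose that $X$ contains a $K$-RUD sequence of length at least $n^\kappa$.
After discarding vectors, we may assume that its length is $k$. We claim that
\begin{equation}\label{eq:final}
K\ge\frac{\Lambda}{6M+8}.
\end{equation}
This is clear if $K>L$, because $L\ge\Lambda$. If $K\le L$,
Proposition~\ref{prop:sparse} provides a family $(y_i)_{i\in Q}$, which is again
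$K$-RUD. Let $I\subset Q$ be the set given by Proposition~\ref{prop:lower}. By
Definition~\ref{def:RUD} and Proposition~\ref{prop:upper},
\[
\frac\Lambda2\le\Norm{\sum_{i\in I}y_i}
\le K\,\E\Norm{\sum_{i\in I}\eps_iy_i}\le K(3M+4).
\]
This proves \eqref{eq:final}. The numbers $\delta$ and $M$ depend only on $J$
and $\kappa$, and
\[
\Lambda\ge\frac12\Bigl(\frac{\delta\log n}{4\log\log n}\Bigr)^{1/J}.
\]
Hence \eqref{eq:quant} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $K\ge1$ and $\eta>0$. Since $(J+1)/(3J+2)\to1/3$, we can choose $J$ and
$\kappa$ with
\[
\frac{J+1}{3J+2}<\kappa<\min\Bigl\{\frac13+\eta,\frac12\Bigr\}.
\]
For large $n$ the right-hand side of \eqref{eq:quant} exceeds $K$. The space of
Theorem~\ref{thm:quant} then contains no $K$-RUD sequence of length at least
$n^\kappa$, and in particular no $K$-unconditional one. Thus
$u_K(n)<n^\kappa<n^{1/3+\eta}$.
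\end{proof}

\begin{remark}
By \eqref{eq:sandwich}, the space $X$ is $L$-isomorphic to a subspace of
$\ell_\infty^{2n}$. The theorem of \cite{STJ} quoted in the introduction
therefore gives a $2L$-unconditional sequence in $X$ of length $n^{1/2-o(1)}$.
When $J=1$ we have $L=\Lambda$. So for $2/5<\kappa<1/2$, the smallest
unconditional constant of a sequence of length $\lceil n^\kappa\rceil$ in this
space has order exactly $\log n/\log\log n$, with constants depending on
$\kappa$.
\end{remark}

\end{document}
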